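\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\mathbb H}}
\renewcommand{\L}{{\mathcal L}}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\veps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title{Dimer integrable systems on arbitrary surface graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goncharov and Kenyon proved that the dimer model on a minimal bipartite graph on a torus is an integrable system. We drop both hypotheses, and determine all bipartite graphs on all closed oriented surfaces for which the model is integrable.

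Every bipartite graph on a torus which has a dimer cover is of this kind. Its Hamiltonians extend to a classical and a quantum integrable system. The missing integrals become monomials after a sequence of mutations. The system is also superintegrable.

On a surface of any genus the Hamiltonians commute if and only if the graph contains no pair of pants with three non-separating boundary curves whose complement has a dimer cover. Whenever they commute, they have commuting quantizations, and they belong to a classical integrable system of algebraic functions. Suppose that the graph is connected, that every edge lies in a dimer cover, and that the Newton polytope has an interior lattice point. Then the Hamiltonians do not commute if the genus is at least two.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite bipartite graph embedded in a closed connected oriented surface $S$. We assume only that $\Gamma$ has a \emph{dimer cover}, that is, a perfect matching. The graph may be disconnected and may have multiple edges, and its faces need not be discs.

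Sorting the dimer covers by homology class, one gets functions on the Poisson variety of edge weights modulo gauge transformations. The main theorem of \cite{GK} says that they form an integrable system if $S$ is a torus $\T$ and $\Gamma$ is \emph{minimal}. The latter means that zig-zag paths on the universal cover have neither self-intersections nor parallel bigons. In this paper we treat all pairs $(\Gamma,S)$.

\subsection{The dimer Hamiltonians on a surface.}

Put $\Lambda=\Lambda_\Gamma=H_1(\Gamma,\Z)$ and $\L_\Gamma={\rm Hom}(\Lambda,\C^*)$. A cycle $y$ defines a monomial $X_y$ on $\L_\Gamma$. The Poisson bracket of \cite{GK} is
$$\{X_y,X_{y'}\}=\veps(y,y')X_yX_{y'},$$
where $\veps$ is the intersection form of the conjugate surface, obtained by reversing the cyclic orders at the white vertices. We write $2\widehat g$ for the rank of $\veps$. The kernel of $\veps$ is spanned by the zig-zag paths. The corresponding monomials are the \emph{Casimirs}.

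A Poisson commutative field of algebraic functions on $\L_\Gamma$ has transcendence degree at most $\dim\L_\Gamma-\widehat g$. We call it a \emph{complete system} if equality holds. It then gives a Liouville integrable system on a finite cover of the generic symplectic leaf.

Let $\pi:\Lambda\to H_1(S,\Z)$ be the natural map. Fix a dimer cover $M_0$, and set $[M]=\pi(M-M_0)$. The convex hull of the classes $[M]$ is the \emph{Newton polytope} $N\subset H_1(S,\R)$. Let $x_e$ be the edge weights. For a lattice point $a\in N$ put
$$H_a=\sum_{[M]=a}x^M,\qquad x^M=\prod_{e\in M}x_e,\qquad R_a=H_a/H_0 .$$
The ratios $R_a$ are rational functions on $\L_\Gamma$, which we call the \emph{Hamiltonians}. If the $H_a$ commute after division by some common factor, as they do in \cite{GK}, then the $R_a$ commute.

\subsection{Integrability on an arbitrary surface.}

A subgraph with a dimer cover is \emph{conformal} if the graph left after deleting its vertices also has a dimer cover. A \emph{theta graph} consists of a black and a white vertex joined by three paths with disjoint interiors. Its neighbourhood in $S$ is either a one-holed torus or a pair of pants.

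\begin{definition}
An \emph{essential pair of pants} in $\Gamma$ is a conformal theta subgraph whose neighbourhood is a pair of pants and whose three loops are non-zero in $H_1(S,\Z)$.
\end{definition}

Here is our main result. The quantum monomials $X_M$ are defined in Section \ref{s2}.

\begin{theorem}\label{A}
For any bipartite graph $\Gamma\subset S$ with a dimer cover, the following are equivalent.

a) The Hamiltonians $R_a$ Poisson commute.

b) The Hamiltonians $R_a$ belong to a complete system.

c) There are integers $f(M)$ such that the elements $A_0^{-1}A_a$ commute, where $A_a=\sum_{[M]=a}q^{-f(M)}X_M$.

d) $\Gamma$ contains no essential pair of pants.
\end{theorem}

Condition d) always holds on a torus. Indeed, three disjoint non-contractible simple curves there have classes $\pm c$, and these cannot add up to zero.

The non-trivial Hamiltonians of \cite{GK} correspond to the interior lattice points of $N$. In higher genus one such point already destroys integrability. A graph is \emph{elementary} if it is connected and each edge lies in a dimer cover.

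\begin{theorem}\label{B}
Let $\Gamma$ be an elementary graph on a surface of genus at least two. If $N$ contains a lattice point in its interior in $H_1(S,\R)$, then the Hamiltonians do not commute.
\end{theorem}

\subsection{Arbitrary graphs on a torus.}

On a torus we get more precise statements.

\begin{theorem}\label{C}
Let $\Gamma\subset\T$ be any bipartite graph with a dimer cover. Let $r$ be the number of Hamiltonians which are independent modulo the Casimirs.

i) The $R_a$, where $a\ne0$ runs over all lattice points of $N$, commute and are algebraically independent.

ii) There are subtraction free rational functions $G_1,\dots,G_{\widehat g-r}$ which, together with the Hamiltonians and the Casimirs, generate a complete system. A single composition of mutations takes all the $G_i$ to monomials.

iii) The system is superintegrable: the rational functions commuting with all $R_a$ form a field of transcendence degree $\dim\L_\Gamma-r$.
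\end{theorem}

\begin{theorem}\label{D}
The functions $R_a$ and $G_i$ and the Casimirs of Theorem \ref{C} are the values at $q=1$ of commuting $*$-invariant elements of the skew field of the quantum torus of $\Lambda$.
\end{theorem}

For minimal graphs $r=\widehat g$. In genus at least two the integrals which we add in Theorem \ref{A}b) are algebraic functions. We do not prove that they can be chosen rational, and we do not quantize them.

\subsection{Examples.}

1. Take the hexagonal graph on $\T$ with two vertices, and replace one edge by $m$ parallel edges. There are two non-constant Hamiltonians, while $\widehat g=\lfloor m/2\rfloor$. So the number of the functions $G_i$ is unbounded for a fixed polygon.

2. Double all three edges instead, with weights $x_i,x_i'$. Then $\dim\L_\Gamma=5$ and $\widehat g=2$. The ratios of the sums $x_i+x_i'$ and the Casimir $c=\prod x_i/x_i'$ generate a complete system. They define a rational map to ${\mathbb P}^2\times\C^*$ which has irreducible generic fibre and is onto in codimension one. Hence a Laurent polynomial commuting with the Hamiltonians is a function of $c$. Without minimality one therefore has to use rational functions.

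3. Let $g\ge2$. Join two vertices by edges labelled by $\Z/(2g+1)$, with the cyclic orders $i\mapsto i+1$ and $i\mapsto i-2$. This graph has one face and genus $g$. It is minimal, since it lifts to a regular hyperbolic tiling, where zig-zag paths follow geodesics. Some three edges have opposite cyclic orders at the two vertices, and they form an essential pair of pants. So the theorem of \cite{GK} fails in every genus $g\ge2$.

4. Use the order $i\mapsto i+1$ at both vertices, and then replace each edge by any number of parallel edges. These graphs have genus $g$ and satisfy d).

\subsection{Historical remarks.}

The minimal case is \cite[Theorems 1.2, 1.3 and 3.7]{GK}, which uses \cite{KO}. Its algebraic geometry was developed in \cite{Fo,GI}. Fock and Marshakov \cite{FM} described these systems by loop groups, and discussed a non-minimal example. Commuting Hamiltonians for networks on a torus were constructed in \cite{GSTV}. Izosimov \cite{Iz} identified them with the dimer Hamiltonians without assuming minimality, and left completeness aside. For two-dimensional $N$, the independence in Theorem \ref{C}i) also follows from \cite{BIU} and \cite{GK}. So the new parts of Theorem \ref{C} are ii) and iii). Part iii) is an analogue of Reshetikhin's theorem on double Bruhat cells of simple groups \cite{Re}. An affine version of that theorem was anticipated in \cite{Wi}.

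On the torus we rely on the theorem of Galashin and George \cite{GG} on move-reduced graphs. From \cite{GK} we borrow the exchange of loops between two dimer covers, the function $\varphi$ of Section \ref{s5}, and the description of the spider move as a mutation. The observation that merging two parallel edges is a mutation followed by a projection goes back to \cite{FG2}. The area count in Section \ref{s5} extends the one in \cite{Gu}, and deleting edges at self-crossings is used in \cite{BIU}. Lemma \ref{span} is a variant of a theorem of Little \cite{Li}. Lemma \ref{round} is an argument with height functions as in \cite{Pr}. The coordinates $h_F$ of Section \ref{s73} are a version of the Coulomb gauges of \cite{KLRR}.

\subsection{The structure of the paper.}

Section \ref{s2} extends the form $\veps$ to dimer covers. In Section \ref{s3} we prove that a), c) and d) are equivalent. Sections \ref{s4}--\ref{s6} deal with the torus. In Section \ref{s7} we prove Theorem \ref{B} and finish the proof of Theorem \ref{A}.

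\section{Pairings on the lattice of dimer covers}\label{s2}

\subsection{The local pairing.}

Orient the edges from black to white. Let $\tL=\tL_\Gamma$ be the lattice of integral $1$-chains $y$, equipped with an integer $\deg y$ such that $\sum_{e\ni v}y_e=\deg y$ at every vertex $v$. Cycles have degree $0$ and dimer covers have degree $1$. A \emph{loop} is an oriented simple closed path. The difference of two dimer covers is a sum of disjoint conformal loops.

Mark one corner at each vertex. The counterclockwise order of the edges, read from the mark, is then a linear order. Put
$$\langle y,y'\rangle=\frac12\sum_v{\rm sgn}(v)\sum_{e<e'\text{ at }v}(y_ey'_{e'}-y_{e'}y'_e),$$
where ${\rm sgn}(v)$ is $1$ for white and $-1$ for black vertices. On cycles this form equals $\veps$, by \cite[Section 8]{GK}. For a loop $\gamma$ set
\begin{align*}
t(\gamma)&=\tfrac12\bigl(\#\{\text{marks on the left of }\gamma\}-\#\{\text{marks on the right of }\gamma\}\bigr),\\
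\beta(y,\gamma)&=\tfrac12\sum_{v\in\gamma}\Bigl(\sum_{e\ni v\text{ on the left}}y_e-\sum_{e\ni v\text{ on the right}}y_e\Bigr).
\end{align*}
Only the marks at the vertices of $\gamma$ are counted.

\begin{lemma}\label{loc}
For $y\in\tL$ one has $\langle y,\gamma\rangle=\beta(y,\gamma)-t(\gamma)\deg y$.
\end{lemma}

\begin{proof}
Let $\gamma$ enter $v$ along $i$ and leave along $o$. Let $[e,e']$ be $1$, $0$ or $-1$ according as $e<e'$, $e=e'$ or $e>e'$. For either colour, $v$ contributes $\frac12\sum_ey_e([e,i]+[o,e])$ to $\langle y,\gamma\rangle$ and $\frac12[i,o]$ to $t(\gamma)$. The sum $[e,i]+[i,o]+[o,e]$ is $1$ if $e$ is on the left, $-1$ if $e$ is on the right, and $0$ if $e\in\{i,o\}$.
\end{proof}

In particular the form is integral on $\tL=\Lambda\oplus\Z M_0$. If $M-M'$ is the sum of disjoint loops $\gamma_i$, then $\beta(M,\gamma_i)=0$, and so
\begin{equation}\label{MM}
\langle M,M'\rangle=\sum_it(\gamma_i).
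\end{equation}
If $\gamma$ has length $2n$ and no edges are attached to it on the left, then
\begin{equation}\label{face}
\beta(y,\gamma)=\sum_{e\in\gamma}y_e-n\deg y .
\end{equation}

\subsection{Quantum tori and mutations.}

We recall some facts from \cite{FG1}. A lattice with an integral skew form $(\ ,\ )$ defines a quantum torus, with the product $X_yX_{y'}=q^{(y,y')}X_{y+y'}$. The antiinvolution $*$ fixes each $X_y$ and inverts $q$. The \emph{mutation} $\mu_v$ in the direction of a lattice vector $v$ is the conjugation by $\prod_{k\ge1}(1+q^{2k-1}X_v)^{-1}$. It is an automorphism of the skew field of fractions which commutes with $*$, and
\begin{equation}\label{mut}
\begin{array}{ll}
\mu_v(X_y)=X_y+X_{y+v}&\text{if }(y,v)=-1,\\
\mu_v(X_y)=X_y&\text{if }(y,v)=0,\\
\mu_v(X_y+X_{y+v})=X_y&\text{if }(y,v)=1.
\end{array}
\end{equation}
At $q=1$ it becomes the birational Poisson map $X_y\mapsto X_y(1+X_v)^{-(y,v)}$.

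In Theorem \ref{A}c) we use the lattice $\tL$ with the form $\langle\ ,\ \rangle$. The ratios $A_0^{-1}A_a$ lie in the skew field of $\Lambda$.

\subsection{The canonical pairing on a torus.}\label{s23}

For a loop on $\T$ let $\rot(\gamma)$ be $1$ if it bounds a disc on its left, $-1$ if it bounds a disc on its right, and $0$ otherwise.

\begin{lemma}\label{can}
For any bipartite graph on $\T$ there is a unique skew form on $\tL$ such that $(y,\gamma)=\beta(y,\gamma)+\rot(\gamma)\deg y$ for all $y$ and all loops $\gamma$. It restricts to $\veps$ on $\Lambda$.
\end{lemma}

\begin{proof}
Uniqueness holds since $\tL/\Lambda$ has rank at most one. Draw the graph on a flat torus so that at each vertex all edges leave tangent to the upward direction, and the mark points down. Let $\theta_e$ be the total turning of the edge $e$. At a vertex, a loop turns by $-\pi$ if the mark is on its left, and by $\pi$ otherwise. Its total turning is $2\pi\rot(\gamma)$. Hence $t(\gamma)+\rot(\gamma)=\lambda(\gamma)$, where $\lambda(y)=\sum y_e\theta_e/2\pi$. Now take
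$(y,y')=\langle y,y'\rangle+\lambda(y')\deg y-\lambda(y)\deg y'$.
\end{proof}

On a torus we use this form, and put $\HH_a=\sum_{[M]=a}X_M$. If $M-M'=\sum\gamma_i$, then $(M,M')=-\sum\rot(\gamma_i)$. Exchange the edges of $M$ and $M'$ along all non-contractible $\gamma_i$. This involution preserves $M+M'$ and $(M,M')$, and it interchanges $[M]$ and $[M']$. Therefore
\begin{equation}\label{comm}
\HH_a\HH_b=\HH_b\HH_a .
\end{equation}

\subsection{Extending a complete system.}

Complete systems make sense for any lattice with a skew form. Let $d(\Lambda)$ be their transcendence degree. It equals the rank of a maximal isotropic sublattice. We write $\C(I)$ for the field generated by the $X_y$, $y\in I$.

\begin{lemma}\label{ext}
Let $\Lambda_0\subset\Lambda$ be a sublattice, and ${\mathcal R}$ a complete system for $\Lambda_0$. Let $I$ be a maximal isotropic sublattice of $\Lambda_0^\perp$. Then ${\mathcal R}\cdot\C(I)$ is a complete system for $\Lambda$.
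\end{lemma}

\begin{proof}
We work over $\Q$. Write $\Lambda_0=U\oplus D_0$, where $D_0=\Lambda_0\cap\Lambda_0^\perp$ and $U$ is symplectic of rank $2g_0$. By completeness, $\C(D_0)$ is algebraic over ${\mathcal R}$. If $D_0\subset W\subset\Lambda_0^\perp$, then $W\cap\Lambda_0=D_0$, and hence
\begin{equation}\label{trdeg}
{\rm tr.deg}\ {\mathcal R}\cdot\C(W)=g_0+\rk W .
\end{equation}
The space $I$ contains $D_0$, so it is maximal isotropic in $U^\perp$. Thus $\rk I=d(\Lambda)-g_0$.
\end{proof}

\section{When the Hamiltonians commute}\label{s3}

\subsection{Elementary graphs.}

We use the following standard facts \cite{LP}. Given a dimer cover $M$, direct its edges from white to black and the other edges from black to white. The graph is elementary if and only if this directed graph is strongly connected. In that case the differences of dimer covers span $\Lambda$. The convex hull of the dimer covers, called the \emph{matching polytope}, consists of all non-negative real chains of degree $1$. Its faces are the matching polytopes of subgraphs. Its edges correspond to conformal loops. A two-dimensional face is either a parallelogram, given by two disjoint loops, or a triangle, given by a conformal theta subgraph.

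\begin{lemma}\label{span}
Let $Y$ be an elementary graph. Then $P_Y=\sum_Mx^M$ is irreducible. A linear function on $\Lambda_Y$ which vanishes on all conformal loops through a given edge $e_0$ is zero.
\end{lemma}

\begin{proof}
The polynomial $P_Y$ has degree one in each variable, so a factorization splits the edges into two sets. Two adjacent edges never occur in one monomial, so they lie in the same set. Since $Y$ is connected, $P_Y$ is irreducible.

We may assume $Y\ne e_0$. Write $P_Y=A+B$, where $B$ collects the covers containing $e_0$. Then $A$ and $B$ are non-zero and coprime. Extend the given function to a linear function $\chi$ on chains, and define a derivation by $\delta x^y=\chi(y)x^y$. We have
$$A\,\delta B-B\,\delta A=\sum_{M\not\ni e_0,\ M'\ni e_0}\chi(M'-M)\,x^{M+M'}=0,$$
because exchanging $M$ and $M'$ along all loops not containing $e_0$ reverses the sign of $\chi(M'-M)$. Hence $\delta A=cA$ and $\delta B=cB$ for a constant $c$. So $\chi$ is constant on dimer covers.
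\end{proof}

\subsection{The obstruction.}

\begin{lemma}\label{theta}
Let $\gamma_1,\gamma_2,\gamma_3$ be the loops of a theta graph, with $\sum\gamma_i=0$. If they bound a pair of pants lying on their left, then $\sum t(\gamma_i)=1$. If the neighbourhood is a one-holed torus, then $\sum t(\gamma_i)=0$ and all $\pi(\gamma_i)$ are non-zero.
\end{lemma}

\begin{proof}
The contributions of a $2$-valent vertex cancel. At a $3$-valent vertex of a pair of pants, the mark is on the right of one loop and on the left of the other two. This contributes $1/2$. Reversing the cyclic order at the vertex changes the contribution to $-1/2$. In a one-holed torus any two of the loops have intersection number $\pm1$.
\end{proof}

\noindent{\bf Proof of a) $\Rightarrow$ d).}
An essential pair of pants has three dimer covers. Extend them by the same cover of the complement. We get covers $M_1,M_2,M_3$ with distinct classes $a,b,c$. Extend the bracket to the edge weights by $\{x_e,x_{e'}\}=\langle e,e'\rangle x_ex_{e'}$. Then
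$$H_c^3\,\{H_a/H_c,H_b/H_c\}=\{H_a,H_b\}H_c+\{H_b,H_c\}H_a+\{H_c,H_a\}H_b .$$
The graph $M_1\cup M_2\cup M_3$ has no other dimer covers. So the coefficient of $x^{M_1+M_2+M_3}$ on the right is $\langle M_1,M_2\rangle+\langle M_2,M_3\rangle+\langle M_3,M_1\rangle$. It equals $\pm1$ by (\ref{MM}) and Lemma \ref{theta}.\hfill$\Box$

\subsection{Separating loops.}

In this subsection $Y\subset S$ is an elementary graph without essential pairs of pants, and $\pi(\Lambda_Y)\ne0$. A loop $\gamma$ with $\pi(\gamma)=0$ separates $S$. The \emph{sides} of $\gamma$ are the parts of $Y$ in the two closed halves of $S$. A side is \emph{small} if $\pi$ vanishes on its cycles.

\begin{lemma}\label{small}
A conformal loop $\gamma\subset Y$ with $\pi(\gamma)=0$ has exactly one small side.
\end{lemma}

\begin{proof}
The cycles of the two sides span $\Lambda_Y$, so at most one side is small.

Let $G$ be a side which is not small. Delete the edges of $\gamma$ from $G$, merge the black vertices of $\gamma$, merge its white vertices, and join the two resulting vertices by an edge $e_0$. The new graph $G^*$ is elementary. Indeed, take a cover of $Y$ for which $\gamma$ is directed. Strong connectivity passes from $Y$ to $G$, since an excursion to the other side can be replaced by an arc of $\gamma$. It then passes to $G^*$. The map $\pi$ descends to a non-zero map on $\Lambda_{G^*}=\Lambda_G/\Z\gamma$. By Lemma \ref{span}, it is non-zero on some conformal loop through $e_0$. This loop gives a path $P$ in $G$ from a black vertex of $\gamma$ to a white one, such that $\gamma\cup P$ is a conformal theta subgraph of $G$ on which $\pi\ne0$.

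Suppose that neither side is small. We get two such paths $P_1,P_2$ on opposite sides, where $P_i$ goes from $b_i$ to $w_i$. Let $\eta_i$ be the arc of $\gamma$ from $w_i$ to $b_i$, and $C_i=P_i+\eta_i$. The classes $\pi(C_1),\pi(C_2)$ are non-zero and are carried by different halves of $S$. So they are linearly independent. Reversing $\gamma$ if necessary, we may assume that $\eta_1$ meets $\eta_2$. There is a cover of $Y$ for which $\gamma$, $C_1$ and $C_2$ are all directed.

If $\eta_1\cap\eta_2$ is connected, put $\Theta=C_1\cup C_2$. Otherwise $\eta_1\cap\eta_2$ consists of the arcs from $w_1$ to $b_2$ and from $w_2$ to $b_1$. Together with $P_1$ and $P_2$ they form a directed loop $C=C_1+C_2-\gamma$, and we put $\Theta=C_1\cup C$. In both cases $\Theta$ is a theta graph. It is conformal, being a union of directed loops. Up to sign, the classes of its loops are $\pi(C_1)$, $\pi(C_2)$ and their sum or difference. Its neighbourhood is planar, because $P_1$ and $P_2$ lie on opposite sides of $\gamma$. So $\Theta$ is an essential pair of pants, a contradiction.
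\end{proof}

For a conformal loop put $\tau(\gamma)=0$ if $\pi(\gamma)\ne0$. Otherwise put $\tau(\gamma)=1$ if the small side is on the right, and $\tau(\gamma)=-1$ if it is on the left.

\begin{proposition}\label{pot}
There is an integer valued function $f$ on the dimer covers of $Y$ such that $t(\gamma)-\tau(\gamma)=f(M)-f(M')$ whenever $M-M'$ is a loop $\gamma$.
\end{proposition}

\begin{proof}
View $t-\tau$ as a $1$-cochain on the matching polytope. It suffices to show that it is closed on two-dimensional faces. For parallelograms this is clear. For one-holed tori it follows from Lemma \ref{theta}. For a conformal pair of pants, oriented as in that lemma, we need $\sum\tau(\gamma_i)=1$.

Either one or all three of the $\gamma_i$ separate. If only $\gamma_1$ does, its left side contains $\gamma_2$, and so $\tau(\gamma_1)=1$. If all three do, the cycles of their right sides span $\Lambda_Y$. So one right side, say that of $\gamma_1$, is not small. The left side of $\gamma_1$ is then small, and it contains the other two right sides. The values of $\tau$ are $-1,1,1$.
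\end{proof}

\subsection{The quantum Hamiltonians commute.}

\noindent{\bf Proof of d) $\Rightarrow$ c) $\Rightarrow$ a).}
The components of the union of all dimer covers of $\Gamma$ are elementary and conformal. Apply Proposition \ref{pot} to those on which $\pi\ne0$. On the others put $\tau=t$ and $f=0$. Let $f$ be the sum over the components. If $M-M'=\sum\gamma_i$, then (\ref{MM}) gives
$$\langle M,M'\rangle=f(M)-f(M')+\sum\tau(\gamma_i).$$
Put $B_a=\sum_{[M]=a}q^{f(M)}X_M$. Then
$$A_aB_b=\sum_{[M]=a,\ [M']=b}q^{\sum\tau(\gamma_i)}X_{M+M'} .$$
Exchanging $M$ and $M'$ along all loops with $\pi(\gamma_i)\ne0$, we get $A_aB_b=A_bB_a$. In particular $A_0^{-1}A_b=B_bB_0^{-1}$. Hence the product
$$(A_0^{-1}A_a)(A_0^{-1}A_b)=A_0^{-1}A_aB_bB_0^{-1}$$
is symmetric in $a$ and $b$. This proves c). Its first order term at $q=1$ is a).\hfill$\Box$

\section{Reductions of torus graphs and mutations}\label{s4}

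Galashin and George \cite{GG} use two invertible \emph{moves}: the spider move, and the shrinking of a $2$-valent vertex with distinct neighbours. They also use three \emph{reductions}: deleting one of the two edges of a bigon face, deleting a leaf together with its neighbour, and deleting an isolated edge. All five operations preserve the existence of a dimer cover.

\begin{proposition}\label{red}
Let $\Gamma'$ be obtained from $\Gamma\subset\T$ by moves and reductions. Then there is an embedding $\iota:\tL_{\Gamma'}\to\tL_\Gamma$ which preserves the degree, the form of Lemma \ref{can} and the homology classes of cycles, and a composition $\mu$ of maps $\mu_v^{\pm1}$ with $v\in\Lambda_\Gamma$, such that
$$\mu(\HH_a)=\iota(\HH'_a)\quad\text{for all }a .$$
Here the labels of the $\HH_a'$ are shifted by a common vector.
\end{proposition}

\begin{proof}
Since $\iota\mu_v=\mu_{\iota v}\iota$, it is enough to treat a single operation. By Lemma \ref{can}, deleting an edge $e$ gives an isometric embedding of $\tL_{\Gamma-e}$ with image $\{y_e=0\}$. If a face $F$ is bounded by a loop of length $2n$, then (\ref{face}) gives
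\begin{equation}\label{tface}
(y,\partial F)=\sum_{e\in\partial F}y_e-(n-1)\deg y .
\end{equation}

{\it Leaves and isolated edges.} The other edges at the neighbour of a leaf lie in no dimer cover, so we can delete them. Removing an isolated edge changes neither the lattice nor the form.

{\it Shrinking.} Let $u$ be $2$-valent with neighbours $v,v'$. Forgetting the two edges at $u$ identifies the lattices and the dimer covers. We check that $\beta(y,\gamma)$ is preserved for each loop $\gamma$ of the shrunk graph. This is clear unless the lift of $\gamma$ passes through just one of $v,v'$, say $v$. In that case $y_{vu}$ equals the sum of $y$ over the edges at $v'$ other than $uv'$. After shrinking, these edges lie on the same side of $\gamma$ as $vu$ did.

{\it Bigons.} Let $\partial F=e_1-e_2$. Deleting $e_1$ or $e_2$ gives isotopic graphs, so we delete $e_1$. By (\ref{tface}), $(M,\partial F)$ is $1$ if $M$ contains $e_1$ or $e_2$, and $0$ otherwise. The covers containing $e_1$ are the chains $M+\partial F$ with $e_2\in M$. By (\ref{mut}), $\mu_{\partial F}$ removes exactly these terms from $\HH_a$.

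{\it The spider move.} Up to shrinking and expanding, it is the following operation. Let $F$ be a face with distinct vertices $v_1,\dots,v_4$ in counterclockwise order, where $v_1$ is black. Let $e_i=v_iv_{i+1}$. Replace these four edges by a smaller square $F'$ with edges $e_i'=v_i'v_{i+1}'$, and four legs $l_i=v_iv_i'$. Write $y_i=y_{e_i}$ and $m=\deg y$. Define $J:\tL_\Gamma\to\tL_{\Gamma'}$ by keeping the outside coordinates and assigning
$$l_i:\ y_{i-1}+y_i,\qquad e_1':\ y_3,\qquad e_3':\ y_1,$$
$$e_2':\ m-y_1-y_2-y_3,\qquad e_4':\ m-y_1-y_3-y_4 .$$
Then $J(\partial F)=-\partial F'$, and (\ref{tface}) gives $(Jy,J\partial F)=(y,\partial F)$. Shrinking $v_3'$ and $v_4'$ turns $\Gamma'-e_3'$ into $\Gamma-e_1$. On $\{y_1=0\}$ the map $J$ is the resulting isometry. Since $\tL_\Gamma=\{y_1=0\}\oplus\Z\,\partial F$, and similarly for $\Gamma'$, the map $J$ is an isometric isomorphism.

Now apply $J\mu_{\partial F}$ to $\HH_a$, using (\ref{mut}) and (\ref{tface}).
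\begin{itemize}
\item If $M$ has no edge on $F$, then $X_M$ goes to $X_{JM}+X_{J(M+\partial F)}$. These are the covers with the edges $e_2',e_4'$ and with the edges $e_1',e_3'$.
\item If $e_i$ is the only edge of $M$ on $F$, then $X_M$ goes to $X_{JM}$. This is the cover with the edges $l_i,l_{i+1},e'_{i+2}$.
\item If $e_2,e_4\in M$, then $X_M+X_{M+\partial F}$ goes to $X_{JM}$. This is the cover with all four legs.
\end{itemize}
Each cover of $\Gamma'$ appears once. So $J\mu_{\partial F}(\HH_a)=\HH_a'$, which handles the move and its inverse.
\end{proof}

\section{Move-reduced graphs on a torus}\label{s5}

A graph is \emph{move-reduced} if no reduction applies to it, even after a sequence of moves. Our zig-zag paths turn right at black vertices and left at white ones. Their classes $[Z]$ add up to zero. Arranged counterclockwise, they bound a convex polygon $N_z$, possibly degenerate. Let $k_Z\ge0$ be the lattice length of $[Z]$, and $(k)_+=\max(k,0)$.

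\begin{theorem}[{\cite[Section 1.2 and Theorem 1.3]{GG}}]\label{GGthm}
Every bipartite graph on $\T$ can be made move-reduced by moves and reductions. A move-reduced graph with a dimer cover has no leaves, has no component contained in a disc, and has exactly $2\Area(N_z)+\sum_Z(k_Z-1)_+$ contractible faces. Two different zig-zag paths on it whose classes are non-zero and have the same direction share no vertex.
\end{theorem}

\begin{proposition}\label{mr}
Let $\Gamma$ be a move-reduced graph with a dimer cover. Then the $R_a$, where $a\ne0$ runs over the lattice points of $N$, are algebraically independent and generate a complete system.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is not empty. By Proposition \ref{red}, where $\iota$ is bijective for moves, we may also assume that no $2$-valent vertex has distinct neighbours. Let $V$ and $E$ be the numbers of vertices and edges. All faces are discs or annuli, so
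\begin{equation}\label{euler}
E-V=2\Area(N_z)+\sum_Z(k_Z-1)_+ .
\end{equation}

{\it Step 1. A formula for the area.} Let $Z_e^+$ be the zig-zag path traversing $e$ from black to white, and $Z_e^-$ the one traversing it from white to black. Draw the zig-zag paths as curves which keep black vertices on the left and white ones on the right, and cross only at the midpoints of edges. The crossing at $e$ contributes $+1$ to the intersection number of $Z_e^+$ with $Z_e^-$. Call $e$ \emph{special} if $Z_e^+=Z_e^-$. Let $s_Z$ be the number of special edges on $Z$.

Number the zig-zag paths so that their classes go counterclockwise. Those of class zero may be inserted anywhere. Choose $0\le\alpha_1<\alpha_2<\dots<1$, put $\alpha(Z_i)=\alpha_i$, and define
$$\varphi(e)=\text{fractional part of }\ \alpha(Z_e^-)-\alpha(Z_e^+),\qquad n_v=\sum_{e\ni v}\varphi(e).$$
The second sum telescopes modulo $1$, so $n_v$ is a non-negative integer. Grouping the edges by pairs of zig-zag paths, we get
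$$\sum_{e\text{ not special}}(1-2\varphi(e))=\sum_{i<j}[Z_i]\wedge[Z_j]\,\bigl(1-2(\alpha_j-\alpha_i)\bigr)=2\Area(N_z).$$
Here the terms with $\alpha$ cancel, since $\sum[Z_i]=0$. The left side equals $E-\sum s_Z-\sum n_v$. Let $V_Z$ be the set of vertices all of whose edges are special edges of $Z$. Then $n_v=0$ exactly when $v$ lies in some $V_Z$. Comparing with (\ref{euler}), we find
\begin{equation}\label{zero}
\sum_Z\bigl(s_Z-|V_Z|-(k_Z-1)_+\bigr)+\sum_{v:\ n_v>0}(n_v-1)=0 .
\end{equation}

{\it Step 2. Every term of (\ref{zero}) vanishes.} Let $\Gamma_1$ be $\Gamma$ with the special edges deleted. This deletion smooths the self-crossings of each $Z$, respecting the orientation. It splits $Z$ into disjoint simple curves, which we call \emph{circles}. Let $T_Z$ be the connected graph whose vertices are these circles and whose edges are the $s_Z$ smoothed crossings. At least $k_Z$ circles are non-contractible. There is also a \emph{little} circle around each vertex in $V_Z$.

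If some circle is not little, then $s_Z+1\ge|V_Z|+\max(k_Z,1)$. So the term of $Z$ is non-negative. If all circles are little, then $T_Z$ is a component of $\Gamma$ with a single zig-zag path. It has no leaves and is not a cycle, so the term is positive.

Hence all terms vanish. So $n_v\le1$ for every $v$, and each $T_Z$ is a tree. If $k_Z>0$, the circles which are not little are $k_Z$ non-contractible circles with the same direction. If $k_Z=0$, just one circle is not little, and it is contractible.

{\it Step 3. There are no little circles.} Let $T$ be a component of the subgraph of $T_Z$ spanned by the little circles. It lies in a region bounded by at most two of the other circles. As $T_Z$ is a tree, $T$ is joined to each of them at most once. Since $\Gamma$ has no leaves, $T$ is a path of $2$-valent vertices joining two different circles. These circles have the same direction, so $T$ is on the left of one and on the right of the other. Therefore the two edges leaving $T$ end at vertices of different colours, and $T$ has at least two vertices. An end vertex of $T$ is then $2$-valent with distinct neighbours, which we excluded.

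So $n_v=1$ for all $v$ and all choices of $\alpha$, and $s_Z=(k_Z-1)_+$.

{\it Step 4. There is no zig-zag path of class zero.} Suppose that $k_Z=0$. Take a vertex $v$ on $Z$ and an edge $e\ni v$ with $Z_e^-=Z$. Put $Z'=Z_e^+$. Let $\alpha(Z)$ increase to $\alpha(Z')$, keeping the other values fixed. Then $\varphi(e)\to1$. Since $n_v=1$, the function $\varphi$ tends to $0$ on the other edges at $v$. So each of them either is special, or has $Z^+=Z$ and $Z^-=Z'$. Thus $Z$ passes $v$ once, and $v$ is $2$-valent in $\Gamma_1$.

It follows that $Z$ is a contractible cycle which is a component of $\Gamma_1$. The second zig-zag path of this component is a contractible circle of $Z'$. So $k_{Z'}=0$, and $Z'$ has no special edges. The cycle is then a component of $\Gamma$, contrary to Theorem \ref{GGthm}.

{\it Step 5. The count.} Let $p$ be the number of zig-zag paths, $c$ the number of components of $\Gamma$, and $n$ the number of lattice points of $N_z$. The lattice $\Lambda$ has rank $E-V+c$, and the kernel of $\veps$ has rank $p-c$. By (\ref{euler}), Step 4 and Pick's formula,
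$$d(\Lambda)=\tfrac12(E-V+p)=\Area(N_z)+\tfrac12\sum k_Z=n-1 .$$

We claim that the Newton polygon of $\Gamma_1$ has $n$ lattice points, and that its $n$ polynomials $H_a$ are algebraically independent.

Let $N_z$ be two-dimensional. The zig-zag paths of $\Gamma_1$ are the circles, and they define the same polygon $N_z$. They are simple and non-contractible, so the faces of $\Gamma_1$ are discs. Since $n_v=1$, their cyclic order at a vertex is that of their directions, and each $Z$ supplies at most one circle at a vertex. With Theorem \ref{GGthm}, this shows that circles of the same class share no vertex. A graph with these properties is called properly ordered. By \cite[Section 4]{IU} it is minimal, after shrinking $2$-valent vertices. For minimal graphs the claim is \cite[Theorem 3.12 and Corollary 7.4]{GK}: the Newton polygon is $N_z$, and the spectral curves are dense among the curves with this polygon.

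Let $N_z$ be a segment. By (\ref{euler}), $\Gamma_1$ has $V$ edges. Each vertex has valency at least two, since $n_v=1$ and $\varphi<1$. So $\Gamma_1$ is a union of disjoint non-contractible cycles. It has $\sum k_Z=2(n-1)$ zig-zag paths, and hence $n-1$ cycles. Up to a common factor, the $H_a$ are the elementary symmetric functions of their monodromies. The claim follows.

The $H_a$ of $\Gamma$ specialize to those of $\Gamma_1$ when the special edges get weight zero. So $\Gamma$ has $n-1=d(\Lambda)$ independent ratios, and they commute by (\ref{comm}). Finally, suppose that $N$ had a vertex $a$ outside the polygon of $\Gamma_1$. Then $H_a$ would be non-zero and would specialize to zero, so it would be independent of the $n$ polynomials above. This would exceed the bound $d(\Lambda)$.
\end{proof}

\section{Classical and quantum integrability on a torus}\label{s6}

\noindent{\bf Proof of Theorems \ref{C} and \ref{D}.}
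Transform $\Gamma$ to a move-reduced graph $\Gamma_0$. Take $\mu$ and $\iota$ from Proposition \ref{red}, and put $\Lambda_0=\iota(\Lambda_{\Gamma_0})$. At $q=1$ the map $\mu$ is a Poisson automorphism fixing the Casimirs. It takes the Hamiltonians of $\Gamma$ to those of $\Gamma_0$. By Proposition \ref{mr}, the latter are independent and generate a complete system ${\mathcal R}$ for $\Lambda_0$. This proves i).

Let $D$ be the kernel of $\veps$. Let $D_0$, $g_0$ and $I$ be as in Lemma \ref{ext}. Formula (\ref{trdeg}) gives
$$r=g_0+\rk(D_0+D)-\rk D .$$
The lattice $I$ contains $D_0+D$ and has rank $\rk D+\widehat g-g_0$. So there are vectors $v_1,\dots,v_{\widehat g-r}\in I$ which, together with $D_0+D$, span $I$ over $\Q$. Put
$$G_i=\mu^{-1}(X_{v_i}).$$
These functions are subtraction free, and ii) follows from Lemma \ref{ext}.

The field ${\mathcal R}\cdot\C(\Lambda_0^\perp)$ commutes with ${\mathcal R}$. By (\ref{trdeg}), its transcendence degree is
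$$g_0+\rk\Lambda_0^\perp=g_0+\rk\Lambda-\bigl(2g_0+\rk(D_0+D)-\rk D\bigr)=\dim\L_\Gamma-r .$$
There are no further independent integrals, since the Hamiltonian vector fields span a space of dimension $r$ at a generic point. This proves iii).

In the quantum case take $\HH_a\HH_0^{-1}$, the monomials $X_y$ with $y\in D$, and $\mu^{-1}(X_{v_i})$. The ratios commute and are $*$-invariant by (\ref{comm}). The map $\mu$ commutes with $*$ and takes the ratios into the skew field of $\Lambda_0$. It takes the remaining elements to monomials with exponents in $I$. Since $I$ is isotropic and orthogonal to $\Lambda_0$, all our elements commute.\hfill$\Box$

\section{Integrability on an arbitrary surface}\label{s7}

For a face $\sigma$ of $N$ let $\Gamma_\sigma$ be the union of the dimer covers with class in $\sigma$. These covers span a face of the matching polytope, so they are exactly the covers of $\Gamma_\sigma$. The components of $\Gamma_\sigma$ are elementary and conformal. Up to translation, $\sigma$ is the Minkowski sum of their Newton polytopes.

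\subsection{Lattice points of the Newton polytope.}

The \emph{boundary walks} of a graph follow the boundary of its neighbourhood, with the complement on the left.

\begin{lemma}\label{round}
Suppose that the relative interior of $\sigma$ contains a lattice point. Let $Y$ be a component of $\Gamma_\sigma$ with more than one edge. Then the boundary walks of $Y$ are conformal loops. Moreover, there is a closed sequence of dimer covers of $Y$ whose consecutive differences are these loops, each taken once.
\end{lemma}

\begin{proof}
The lattice point is the class of a real chain $\omega$ of degree $1$, supported on $\Gamma_\sigma$ and positive on all its edges. The cokernel of $\pi$ on $\Lambda_{\Gamma_\sigma}$ embeds in $H_1(S,\Gamma_\sigma;\Z)\cong H^1(S-\Gamma_\sigma,\Z)$, so it has no torsion. Hence
$$\omega=y+\sum_Uh_U\,\partial U,$$
where $y$ is integral, $U$ runs over the components of $S-\Gamma_\sigma$, and $h_U\in\R$. Perturbing $\omega$, we may assume that the $h_U$ are distinct modulo $\Z$. For $0\le u\le1$ put
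$$M(u)=y+\sum_U\lfloor h_U+u\rfloor\,\partial U .$$
Each coordinate of $M(u)$ differs from that of $\omega$ by less than $1$. So $M(u)$ is non-negative, and is a dimer cover. We have $M(1)=M(0)$, and $M(u)$ jumps by each $\partial U$ once.

On $Y$ we have $0<\omega_e<1$. So each edge of $Y$ separates two different regions, and its boundary walks occur in the chains $\partial U$ without cancellation. Each $\partial U$ is a difference of covers, and thus a sum of disjoint conformal loops. It remains to restrict $M(u)$ to $Y$ and add these loops one at a time.
\end{proof}

Call $\Gamma$ \emph{toric} if its neighbourhood is a torus with holes, and all its boundary walks are zero in $H_1(S,\Z)$. Filling the holes, we get a graph on $\T$. The map $\pi$ factors through $H_1(\T,\Z)$, and does so injectively, since intersection numbers are preserved. So the graph on $\T$ has the same bracket and the same Hamiltonians.

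\begin{proposition}\label{hollow}
Let $\Gamma$ be elementary, not toric, and without essential pairs of pants. If the relative interior of $\sigma$ contains a lattice point, then $\rk\pi(\Lambda_Y)\le1$ for every component $Y$ of $\Gamma_\sigma$.
\end{proposition}

\begin{proof}
Let $\pi(\Lambda_Y)\ne0$. Suppose that $Y$ has $V$ vertices, $E$ edges, $p_0$ separating boundary loops and $p_1$ non-separating ones. By Lemma \ref{round} and Proposition \ref{pot}, the sum of $t-\tau$ over the boundary loops is zero. Each mark is on the left of exactly one of them, so the sum of $t$ is $V-E$. A separating boundary loop has its small side on the left, so the sum of $\tau$ is $-p_0$. Hence $V-E+p_0=0$. If the neighbourhood of $Y$ has genus $g_Y$, this means that
$$p_1=2-2g_Y .$$
If $g_Y=0$, the boundary loops span $\Lambda_Y$ and $p_1=2$. So the rank is one.

Otherwise $g_Y=1$ and $p_1=0$, that is, $Y$ is toric. Apply Lemma \ref{small}, for the graph $\Gamma$, to each boundary loop of $Y$. The side containing $Y$ is not small, so the other side is. Therefore $\pi(\Lambda_\Gamma)=\pi(\Lambda_Y)$. Then $\sigma=N$ and $\Gamma=Y$, which we excluded.
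\end{proof}

\noindent{\bf Proof of Theorem \ref{B}.}
Here $\rk\pi(\Lambda)\ge4$, so $\Gamma$ is not toric. By Proposition \ref{hollow} for $\sigma=N$, it contains an essential pair of pants. So the Hamiltonians do not commute, by Section \ref{s3}.\hfill$\Box$

\subsection{Roots on the edges of the Newton polytope.}

An \emph{annulus} of $\Gamma$ is a component $Y$ of $\Gamma_\rho$, for a one-dimensional face $\rho$ of $N$, such that $\pi(\Lambda_Y)\ne0$. On $\Lambda_Y$ we have $\pi(y)=j(y)c$, where $c$ is a primitive vector along $\rho$. Fix a cover $M_Y$ of $Y$, and put
$$Q_Y(z)=\sum_{M\text{ covers }Y}x^Mz^{j(M-M_Y)} .$$
This is a factor of the Laurent polynomial in $z$ whose coefficients are the $H_a$, $a\in\rho$. So its non-zero roots are algebraic over the field of Hamiltonians.

\begin{lemma}\label{roots}
Let $\Gamma$ be as in Proposition \ref{hollow}. Then all $R_a$ are rational functions of the roots of the $Q_Y$, where $Y$ runs over the annuli.
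\end{lemma}

\begin{proof}
If $b,b'$ are adjacent vertices of $N$, then $H_b/H_{b'}$ is a monomial in the roots, up to sign. So the same is true for any two vertices. Now let $a$ be a lattice point in the relative interior of $\sigma$, and $b$ a vertex of $\sigma$. By Proposition \ref{hollow}, $\sigma$ is a sum of segments. Each component $Y$ of $\Gamma_\sigma$ with $\pi(\Lambda_Y)\ne0$ is an annulus: take for $\rho$ an edge of $\sigma$ parallel to the segment of $Y$. The generating function of the covers of $\Gamma_\sigma$ is the product over its components. Hence $H_a/H_b$ is a Laurent polynomial in the roots.
\end{proof}

\subsection{The Hamiltonian flow of a root.}\label{s73}

The next result replaces the reductions of Section \ref{s4}. We integrate the flow of a root explicitly, and pass to the limit along it.

\begin{proposition}\label{flow}
Let $\Gamma$ be an elementary graph with commuting Hamiltonians. Suppose that it has an annulus $Y$ which is not a loop. Then there is a proper spanning subgraph $\Gamma'$ with a dimer cover, and a Poisson automorphism $\Phi$ of the field of algebraic functions on $\L_\Gamma$, which takes the Hamiltonians of $\Gamma'$ onto those of $\Gamma$.
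\end{proposition}

\begin{proof}
{\it Step 1. Coordinates.} The intersection form of $S$ vanishes on $\Lambda_Y$, so the neighbourhood of $Y$ is planar. Filling the holes, we view $Y$ as a graph on a sphere, with faces $F$. By Lemma \ref{round} for the sphere, each $\partial F$ is a conformal loop. A sum of distinct loops $\partial F$ is homologous to a simple curve in $S$, so $j$ takes the value $0$ or $\pm1$ on it. Hence there are faces $F_0,F_1$ with $j(\partial F_0)=-1$ and $j(\partial F_1)=1$, and $j$ vanishes on all other faces. We call the latter \emph{inner}.

Let $\Sigma\subset\L_Y$ be the hypersurface $P_Y=0$, and let $\widetilde\L\subset\L_\Gamma\times\C^*$ be the hypersurface $Q_Y(z)=0$. Both are irreducible by Lemma \ref{span}. In particular the roots of $Q_Y$ are generically simple. Multiplying each $X_y$, $y\in\Lambda_Y$, by $z^{j(y)}$, we get a dominant map $\widetilde\L\to\Sigma$.

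At a generic point of $\Sigma$ consider the chain $\omega=\sum_Mx^MM$. It is a cycle, because $P_Y=0$. Its coordinates $x_e\,\partial P_Y/\partial x_e$ are non-zero, because $P_Y$ is irreducible. Also $j(\omega)\ne0$, because the roots are simple. Rescale $\omega$ so that $j(\omega)=1$. Then there is a unique expression
$$\omega=\sum_Fh_F\,\partial F,\qquad h_{F_0}=0,\quad h_{F_1}=1 .$$
By Kasteleyn's theorem \cite{Ka} there are signs $\kappa_e$ such that $P_Y=\pm\det K$, where $K$ is the adjacency matrix with weights $\kappa_ex_e$. The cofactor matrix of $K$ has rank one at a generic point of $\Sigma$. So there are functions $\psi,\psi^*$ on the vertices with $\omega_e=\psi(b)\,\kappa_ex_e\,\psi^*(w)$ for each edge $e=bw$. In other words,
\begin{equation}\label{gauge}
\text{the weights $x_e$ are gauge equivalent to the weights $\kappa_e\omega_e$.}
\end{equation}
Thus the $h_F$ determine the point of $\Sigma$. The number of inner faces is $\dim\Sigma$. Therefore the $h_F$ of the inner faces are birational coordinates on $\Sigma$. We pull them back to $\widetilde\L$.

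{\it Step 2. The flow.} Differentiating $Q_Y(z)=0$, we get $d\log z=-\sum\omega_e\,d\log x_e$. So
\begin{equation}\label{field}
\{\log z,\log X_y\}=\sum_Fh_F\,\veps(y,\partial F),\qquad y\in\Lambda_\Gamma .
\end{equation}
For $s\in\C^*$ define
$$\phi_s(z)=z,\qquad\phi_s(X_y)=X_y\prod_F\bigl(1+(s-1)h_F\bigr)^{-\veps(y,\partial F)} .$$
By (\ref{face}), the effect on $\L_Y$ is to divide the weight of each edge between faces $F$ and $F'$ by $(1+(s-1)h_F)(1+(s-1)h_{F'})$. In the gauge (\ref{gauge}) this weight is $\pm(h_F-h_{F'})$. One has
$$\frac{s\,(h_F-h_{F'})}{(1+(s-1)h_F)(1+(s-1)h_{F'})}=h_F^{(s)}-h_{F'}^{(s)},\qquad h^{(s)}:=\frac{sh}{1+(s-1)h}.$$
The common factor $s$ is a gauge transformation, and the map $h\mapsto h^{(s)}$ fixes $0$ and $1$. So $\phi_s$ preserves $\widetilde\L$ and takes $h_F$ to $h_F^{(s)}$. The identity
$$(1+(s-1)h)(1+(s'-1)h^{(s)})=1+(ss'-1)h$$
shows that the $\phi_s$ form a birational action of $\C^*$. By (\ref{field}), its generator is the Hamiltonian vector field of $-\log z$. Hence $\phi_s$ preserves the bracket and the invariant volume form of $\L_\Gamma$. It also fixes each $R_a$, since $z$ is algebraic over the commutative field of Hamiltonians.

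{\it Step 3. The limit.} Put $\nu(y)=-\veps(y,\partial F_1)$. As $s\to0$,
$$\phi_s(X_y)=s^{\nu(y)}\bigl(\Phi(X_y)+O(s)\bigr),\qquad\Phi(X_y):=X_y\prod_{F\ne F_1}(1-h_F)^{-\veps(y,\partial F)} .$$
The factors $1-h_F$ are non-zero by Step 1. The rescaling $X_y\mapsto s^{-\nu(y)}X_y$ preserves the bracket and the volume form. Hence so does the limit $\Phi$. In particular, $\Phi$ is a Poisson embedding of fields $\C(\L_\Gamma)\to\C(\widetilde\L)$. It extends to an automorphism of the algebraic closure. This extension is Poisson, since a bracket extends uniquely to algebraic functions.

Take leading terms in $\phi_s(R_a)=R_a$. They do not cancel, as $\Phi$ is injective. We find that the minimum of $\nu(M-M_0)$ over the covers of class $a$ does not depend on $a$. Moreover $R_a=\Phi(H_a'/H_0')$, where $H_a'$ is the sum over the minimizing covers. These covers span a face of the matching polytope, so they are exactly the covers of their union $\Gamma'$.

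It remains to see that $\Gamma'\ne\Gamma$. Some cover of $Y$ contains half of the edges of $\partial F_1$. Since $Y\ne\partial F_1$, another cover contains an edge which touches $\partial F_1$ without lying on it. That cover has fewer edges on $\partial F_1$. By (\ref{face}), $\nu$ is non-zero on the difference of the two covers. So not all covers of $\Gamma$ are minimizing.
\end{proof}

\subsection{Proof of Theorem \ref{A}.}

We know that a), c) and d) are equivalent, and b) clearly implies a). We deduce b) from d) by induction on the number of edges.

Suppose that $\Gamma$ is not elementary. The components $Y_i$ of the union of its dimer covers have fewer edges and satisfy d). Their complete systems generate a complete system for the orthogonal sum of the $\Lambda_{Y_i}$. It contains the Hamiltonians of $\Gamma$, and Lemma \ref{ext} extends it to $\Lambda$.

Let $\Gamma$ be elementary. If it is toric, apply Theorem \ref{C}. Suppose that it is not toric and that all its annuli are loops. Then the roots of the $Q_Y$ are monomials, up to sign. They commute, being algebraic over the field of Hamiltonians. So their exponents lie in a maximal isotropic sublattice $I$. By Lemma \ref{roots}, the complete system $\C(I)$ contains all $R_a$.

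In the remaining case apply Proposition \ref{flow}. The graph $\Gamma'$ satisfies d) and has fewer edges. By induction and Lemma \ref{ext}, its Hamiltonians lie in a complete system on $\L_\Gamma$. The image of this system under $\Phi$ is a complete system which contains the Hamiltonians of $\Gamma$.\hfill$\Box$

\begin{thebibliography}{GSTV}

\bibitem[BIU]{BIU} C. Beil, A. Ishii, K. Ueda, {\it Cancellativization of dimer models}, arXiv:1301.5410.

\bibitem[Fo]{Fo} V. V. Fock, {\it Inverse spectral problem for GK integrable system}, arXiv:1503.00289.

\bibitem[FG1]{FG1} V. V. Fock, A. B. Goncharov, {\it Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FG2]{FG2} V. V. Fock, A. B. Goncharov, {\it Cluster ${\mathcal X}$-varieties, amalgamation, and Poisson--Lie groups}, Progr. Math. 253, Birkh\"auser, 2006.

\bibitem[FM]{FM} V. V. Fock, A. Marshakov, {\it Loop groups, clusters, dimers and integrable systems}, arXiv:1401.1606.

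\bibitem[GG]{GG} P. Galashin, T. George, {\it Move-reduced graphs on a torus}, Trans. Amer. Math. Soc. 377 (2024); arXiv:2212.12962.

\bibitem[GSTV]{GSTV} M. Gekhtman, M. Shapiro, S. Tabachnikov, A. Vainshtein, {\it Integrable cluster dynamics of directed networks and pentagram maps}, Adv. Math. 300 (2016).

\bibitem[GI]{GI} T. George, G. Inchiostro, {\it Dimers and Beauville integrable systems}, arXiv:2207.09528.

\bibitem[GK]{GK} A. B. Goncharov, R. Kenyon, {\it Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013); arXiv:1107.5588.

\bibitem[Gu]{Gu} D. R. Gulotta, {\it Properly ordered dimers, $R$-charges, and an efficient inverse algorithm}, J. High Energy Phys. 10 (2008), 014.

\bibitem[IU]{IU} A. Ishii, K. Ueda, {\it A note on consistency conditions on dimer models}, RIMS K\^oky\^uroku Bessatsu B24 (2011); arXiv:1012.5449.

\bibitem[Iz]{Iz} A. Izosimov, {\it Dimers, networks, and cluster integrable systems}, Geom. Funct. Anal. 32 (2022); arXiv:2108.04975.

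\bibitem[Ka]{Ka} P. W. Kasteleyn, {\it Dimer statistics and phase transitions}, J. Math. Phys. 4 (1963).

\bibitem[KLRR]{KLRR} R. Kenyon, W. Y. Lam, S. Ramassamy, M. Russkikh, {\it Dimers and circle patterns}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[KO]{KO} R. Kenyon, A. Okounkov, {\it Planar dimers and Harnack curves}, Duke Math. J. 131 (2006).

\bibitem[Li]{Li} C. H. C. Little, {\it A theorem on connected graphs in which every edge belongs to a $1$-factor}, J. Austral. Math. Soc. 18 (1974).

\bibitem[LP]{LP} L. Lov\'asz, M. D. Plummer, {\it Matching theory}, North-Holland, 1986.

\bibitem[Pr]{Pr} J. Propp, {\it Lattice structure for orientations of graphs}, arXiv:math/0209005.

\bibitem[Re]{Re} N. Reshetikhin, {\it Integrability of characteristic Hamiltonian systems on simple Lie groups with standard Poisson Lie structure}, Comm. Math. Phys. 242 (2003).

\bibitem[Wi]{Wi} H. Williams, {\it Double Bruhat cells in Kac--Moody groups and integrable systems}, arXiv:1204.0601.

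\end{thebibliography}

\end{document}
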